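# A sign criterion for the rigidity of circle maps with several breaks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, for any number of breaks of any sizes, whether circle maps with breaks are rigid for almost every combinatorics. They are rigid exactly when at most one break has the sign of the total break. In that case the conjugacy is $C^1$ for almost every rotation number and all positions of the breaks. In every other case, almost every combinatorial class contains continuum many piecewise analytic maps whose pairwise conjugacies are singular.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$ and $0<\beta<1$. A *circle map with breaks* is an orientation-preserving homeomorphism $f$ of $\mathbb T$ with distinct marked points $b_1,\dots,b_d$, such that $f$ is $C^{2+\beta}$ with positive derivative on each closed arc between them. The *sizes* of the breaks and the *total break* are
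$$c_i=\log\frac{Df(b_i+)}{Df(b_i-)}\neq0,\qquad c=\sum_i c_i .$$

We assume that the rotation number $\alpha=[0;a_1,a_2,\dots]$ is irrational, with convergents $p_n/q_n$. Then $f$ is conjugate to a rotation and has a unique invariant probability measure $\mu$. The *combinatorics* of $f$ is the pair $(\alpha,\theta)$, where $\theta=(\theta_2,\dots,\theta_d)\in\mathbb T^{d-1}$ and $\theta_i=\mu([b_1,b_i])$.

Two maps $f,g$ with the same sizes and combinatorics are *break-equivalent*. There is then a unique conjugacy $h$, with $hf=gh$, sending each break to the corresponding break. The rigidity problem asks whether $h$ is smooth.

### Previous results

- **One break.** After work of Khanin–Khmelev [KKh] and Khanin–Teplinsky [KT], $C^1$ rigidity for almost every $\alpha$ was proved by Khanin, Kocić and Mazzeo [KK2, KKM]. It fails for some $\alpha$ [KK1].
- **Several breaks, $c=0$.** Here renormalizations are asymptotically piecewise affine. Cunha–Smania [CS] proved rigidity for bounded combinatorics. Berk–Trujillo [BT] proved it for piecewise $C^3$ maps and almost every combinatorics.
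- **Several breaks, $c\ne0$.** Ghazouani–Khanin [GK] found an invariant symplectic structure for renormalization, and Teplinsky [T] found a time-reversing duality. Goncharuk–Gorbovickis–Yampolsky [GGY] proved rigidity under three hypotheses: $\alpha$ has bounded type, the breaks stay separated at all scales, and the breaks are small in terms of these bounds.

The singular conjugacies of [ADM, AM] concern maps that are not break-equivalent.

### New results

We use the following arithmetic condition.

**(D)** For some $B_0$, the set $G=\{n:\ a_k\le B_0(1+|k-n|)^2\text{ for all }k\ge1\}$ has positive lower density.

Numbers of bounded type satisfy (D). So does almost every number. Indeed, in the natural extension of the Gauss map, the event that $a_k\le B_0(1+|k|)^2$ for all $k\in\mathbb Z$ has probability $1-O(1/B_0)$, and the ergodic theorem applies.

**Theorem A (rigidity).** *Suppose that $c_ic>0$ for at most one index $i$, and that $\alpha$ satisfies (D). Then the conjugacy $h$ between any two break-equivalent maps is a $C^1$ diffeomorphism. The oscillation of $\log Dh$ between $x$ and $f^{q_n}x$ is exponentially small in $n$, uniformly in $x$. If $\alpha$ has bounded type, then $Dh$ is Hölder continuous.*

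In particular, the rescaled conjugacies between the renormalizations converge to the identity exponentially fast in $C^1$. The breaks need not be small or separated.

**Theorem B (non-rigidity).** *Suppose that $c_ic>0$ for at least two indices $i$. Then, for Lebesgue almost every $(\alpha,\theta)$, there are continuum many piecewise real-analytic maps with sizes $c_1,\dots,c_d$ and combinatorics $(\alpha,\theta)$, such that the conjugacy $h$ between any two of them has $Dh=0$ almost everywhere.*

*The same holds for some $(\alpha,\theta)$ with $\alpha$ a quadratic irrational and $\theta$ rational.*

Together these theorems settle the almost-everywhere rigidity problem for every choice of sizes. For example, **maps with two breaks are typically rigid if and only if the breaks have opposite signs.**

The last examples in Theorem B have bounded type and separated breaks, because $\operatorname{dist}(\theta_i-\theta_j-k\alpha,\mathbb Z)\ge \mathrm{const}/|k|$ for $k\ne0$. So the smallness hypothesis in the rigidity theorem of [GGY] cannot be removed, and it cannot be made independent of the combinatorics. We make no claim about hyperbolicity of the renormalization operator for large breaks.

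Theorem A is proved with a relative-entropy Lyapunov function for pairs of maps. Its construction was suggested by the Liouville equation, which links the de Sitter tori of Mion-Mouton [M] with the entropy problem for Mallows permutations studied by Starr [S], and by Penner's lambda lengths [P]. No result from those papers is used. Theorem B combines an analysis of large partial quotients with Brouwer degree.

## 2. Preliminaries

Write $|\cdot|$ for Lebesgue measure and $\|\cdot\|$ for the sup norm. Put $Nf=D\log Df$, so that $\int Nf=-c$. Let $\delta_n=|q_n\alpha-p_n|$, and call an arc of $\mu$-measure $\delta_n$ an *$n$-interval*. We use the following classical facts; see [H, Ch. VI–VII] for (F1) and (F2).

**(F1)** We have $\int\log Df\,d\mu=0$ and $|\log Df^{q_n}|\le\operatorname{Var}\log Df$. Lebesgue measure is ergodic for $f$.

**(F2)** The first $q_{n+1}$ iterates of an $n$-interval have disjoint interiors. Hence, on an $n$-interval, $\operatorname{Var}\log Df^i\le2\operatorname{Var}\log Df$ for $0\le i\le2q_{n+1}$.

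**(F3)** There are $C$ and $\lambda<1$ such that $|I|\le C\lambda^{n-k}|J|$ whenever an $n$-interval $I$ meets a $k$-interval $J$ and $k\le n$.

Fact (F3) follows from (F1): intersecting $n$-intervals have comparable lengths, and since $2\delta_{k+2}\le\delta_k$, a $k$-interval is longer by a definite factor than any $(k+2)$-interval inside it.

In Sections 2 and 3, the constants $C$ and $\lambda\in(0,1)$ depend on the maps and may increase from line to line. All levels are at least some fixed large $n_0$.

Fix a point $x_0$ and put $x_k=f^kx_0$. Let $\mathcal P_n$ be the partition by the points $x_k$, $0\le k<q_n+q_{n-1}$. It consists of two towers: $q_n$ iterates of an $(n-1)$-interval, and $q_{n-1}$ iterates of an $n$-interval.

**Lemma 1 (towers equidistribute).** *Let $I$ be an arc with $\mu(I)\le\delta_{n-1}$, let $H\le q_n$, and put $Q=\bigcup_{0\le i<H}f^iI$. For $k\le n$, $J\in\mathcal P_k$ and $\chi$ of bounded variation on $J$,*
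$$\Big|\int_J(1_Q-|Q|)\chi\,dx\Big|\le C\lambda^{n-k}|J|\,(\|\chi\|+\operatorname{Var}\chi).\tag{2.1}$$
*Consequently,*
$$\int_QNf=-c|Q|+O(\lambda^n).\tag{2.2}$$

*Proof.* Let $\sigma=(1_Q-|Q|)dx$. Let $X_k$ be the maximum of $|\sigma(J)|/|J|$ over $J\in\mathcal P_k$. Let $Y_k$ be the supremum of $|\sigma(J')|/|J|$ over arcs $J'\subset J\in\mathcal P_k$. Both are at most $1$.

Let $\chi\ge0$ on $J\in\mathcal P_k$. Replacing $\chi$ by its mean on each atom of $\mathcal P_{k+j}$ gives
$$\Big|\int_J\chi\,d\sigma\Big|\le X_{k+j}\int_J\chi\,dx+C\lambda^jY_{k+j}|J|\operatorname{Var}\chi.\tag{2.3}$$
In particular, $Y_k\le X_{k+j}+C\lambda^jY_{k+j}$.

Let $k<n$. The atom $J$ is an $m$-interval with $m\in\{k-1,k\}$. The points of $J$ whose first return time exceeds $i$ form an arc $J_i$, which is empty for $i\ge2q_{m+1}$. The arcs $f^iJ_i$ partition $\mathbb T$. So $\chi_0=\sum_i1_{J_i}Df^i$ has integral $1$, and (F2) gives $\|\chi_0\|+\operatorname{Var}\chi_0\le 1/(t|J|)$ for a constant $t\in(0,1)$.

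Suppose $x\in J$ and $1_Q(f^ix)\ne1_Q(x)$ for some $i<2q_{m+1}$. Then $x$ lies in one of the first $2q_{m+1}$ preimages of $f^{-1}I$ or of $f^{H-1}I$. Only boundedly many of these arcs meet $J$, because orbit segments of length $q_{m+1}$ are $\delta_m$-separated in $\mu$-distance. By (F3), such points $x$ have measure at most $C\lambda^{n-k}|J|$. Since
$$0=\sigma(\mathbb T)=\sum_i\int_{J_i}Df^i\,(1_Q\circ f^i-|Q|)\,dx,$$
we get $|\int_J\chi_0\,d\sigma|\le C\lambda^{n-k}$. Now apply (2.3) to $1-t|J|\chi_0\ge0$ to obtain
$$X_k\le(1-t)X_{k+j}+C\lambda^jY_{k+j}+C\lambda^{n-k}.$$

For a fixed large $j$, the numbers $N_k=X_k+tY_k/2$ therefore satisfy $N_k\le(1-t/2)N_{k+j}+C\lambda^{n-k}$. Iteration gives $Y_k\le C\lambda^{n-k}$, and integration by parts gives (2.1).

For (2.2), approximate the piecewise Hölder function $Nf$ in $L^1$ by its averages on the atoms of $\mathcal P_{\lfloor n/2\rfloor}$. ∎

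## 3. Proof of Theorem A

Reflecting the circle changes the sign of every $c_i$ and preserves (D). So we may assume $\gamma:=-c\ge0$. If $\gamma>0$, exactly one break has negative size, and **we take $x_0$ to be that break**.

Condition (D) implies $a_n=O(n^2)$. Polynomial factors in $n$ will be absorbed into $O(\lambda^n)$.

### 3.1. Reduction to an interpolation estimate

The function $\varphi=\log Dg\circ h-\log Df$ is continuous, because the breaks cancel. By (F1), it has zero $\mu$-mean and its Birkhoff sums satisfy $\|S_{q_n}\varphi\|\le C$. For $I=[a,b]$ and $Q$ as in Lemma 1, applying (2.2) to both maps gives
$$S_H\varphi(b)-S_H\varphi(a)=\int_{hQ}Ng-\int_QNf=\gamma(|hQ|-|Q|)+O(\lambda^n).\tag{3.1}$$

Define $w$ on the forward orbit of $x_0$ by $w(x_k)=w_k=S_k\varphi(x_0)$. For a partition by points of this orbit, the *interpolant* is the continuous function $W$ that equals $w$ at the nodes and has $e^{-W/2}$ affine on each atom. Let $W_n$ be the interpolant for $\mathcal P_n$, and put $U_n=W_{n+1}-W_n$.

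The oscillation of $W_n$ on atoms of $\mathcal P_n$ is bounded. On $J\in\mathcal P_{n+1}$, the derivative $DU_n$ is a constant multiple of $e^{(W_n+W_{n+1})/2}$. Hence
$$|DU_n|\le C\|U_n\|/|J|\quad\text{on }J.\tag{3.2}$$
With (F3), this gives
$$\operatorname{osc}_IW_n\le C\lambda^n+C\sum_{k<n}\lambda^{n-k}\|U_k\|\qquad(I\in\mathcal P_n).\tag{3.3}$$

We will prove
$$\|U_n\|=O(\lambda^n).\tag{3.4}$$

**Estimate (3.4) implies Theorem A.** The limit $W=\lim W_n$ is continuous. It satisfies $W\circ f-W=\varphi$ on a dense orbit, hence everywhere. The measure $\sigma=e^{-W}dh$ therefore satisfies $\sigma(fE)=\int_EDf\,d\sigma$.

The first $2q_{n+1}$ iterates of an $n$-interval $J$ cover the circle at least once and at most twice. So (F2) gives $\sigma(J)\le C|J|$. Thus $\sigma$ has a density, which is $f$-invariant and therefore constant. This shows $Dh=\mathrm{const}\cdot e^W$.

By (3.3) and (3.4), $W$ has oscillation $O(\lambda^n)$ on atoms of $\mathcal P_n$. For bounded type, these atoms have length at least $C^{-n}$ by (F1) and (F2), so $W$ is Hölder.

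**Proof of (3.4) when $\gamma=0$.** Put $q=q_n$. For $i<q$, (3.1) gives
$$S_q\varphi(x_i)-S_q\varphi(x_0)=S_i\varphi(x_q)-S_i\varphi(x_0)=O(\lambda^n).$$
Every point is within $\mu$-distance $\delta_{n-1}$ of such an $x_i$. By (3.1) again, $S_q\varphi$ has oscillation $O(\lambda^n)$. Its mean is zero, so $\|S_{q_n}\varphi\|=O(\lambda^n)$. Each atom of $\mathcal P_n$ contains at most $a_{n+1}+1$ atoms of $\mathcal P_{n+1}$, and (3.4) follows.

From now on, $\gamma>0$.

### 3.2. Farey steps

We pass from $\mathcal P_n$ to $\mathcal P_{n+1}$ in $a_{n+1}$ steps, which form *block $n$*.

A *state* $(u,v)$ is a partition by $x_0,\dots,x_{u+v-1}$ in which $x_v$ and $x_u$ are the left and right neighbours of $x_0$. Its atoms are $[x_k,x_{k+u}]$ for $k<v$, and $[x_{k+v},x_k]$ for $k<u$. Its *central triple* is $Z=(x_v,x_{u+v},x_u)$. There are two kinds of step.

| Step | Position of $x_{u+v}$ | Next state | Triple $T_0$ | Height $H$ |
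|---|---|---|---|---|
| $+$ | in $(x_0,x_u)$ | $(u+v,v)$ | $(x_0,x_{u+v},x_u)$ | $v$ |
| $-$ | in $(x_v,x_0)$ | $(u,u+v)$ | $(x_v,x_{u+v},x_0)$ | $u$ |

Put $T_k=f^kT_0$. For each $k<H$, the step cuts the atom spanned by $T_k$ at the middle point of $T_k$. In both cases, **$T_H$ is the central triple of the next state**.

All steps in block $n$ have the same sign and have $H=q_n$. Consecutive blocks have opposite signs.

For an atom $I=[a,b]$, and for a state, define
$$\eta(I)=\log\frac{|hI|}{|I|}-\frac{w(a)+w(b)}2,\qquad V=\gamma\sum_I(|hI|-|I|)\,\eta(I).$$

For $p\in[0,1]$ and $s\in\mathbb R$, put
$$\Lambda(p,s)=\log(1-p+pe^s),\qquad\Psi(p,s)=\int_0^s\Lambda(p,t)\,dt,\qquad p^*=\partial_s\Lambda(p,s)\in[0,1].$$
Let $\mathrm{KL}(p'|p)=p'\log\frac{p'}p+(1-p')\log\frac{1-p'}{1-p}$. Pinsker's inequality says that $\mathrm{KL}(p'|p)\ge2(p'-p)^2$. A direct computation gives
$$\mathrm{KL}(p'|p)-sp'=\mathrm{KL}(p'|p^*)-\Lambda(p,s).\tag{3.5}$$
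If $p\le p'$, the function $t\mapsto\Lambda(p',t)-\Lambda(p,t)$ is $1$-Lipschitz and has the sign of $t$. Hence
$$\Psi(p',s)-\Psi(p,s)\ge\tfrac12\big(\Lambda(p',s)-\Lambda(p,s)\big)^2\qquad(p\le p').\tag{3.6}$$
In particular, $0=\Psi(0,s)\le\Psi(p,s)\le\Psi(1,s)=s^2/2$.

To a triple $T=(a,z,b)$ and a real parameter $\kappa$ we attach
$$p=\frac{|[z,b]|}{|[a,b]|},\qquad\tilde p=\frac{|h[z,b]|}{|h[a,b]|},$$
$$m=w(b)-w(a),\qquad r=w(b)-w(z),\qquad s=\frac{m-\kappa}2,$$
and
$$B(T,\kappa)=(m/2-\kappa)r-2\Psi(p,s)-2\Psi(\tilde p,-s),\qquad E(T,\kappa)=r-2\Lambda(p,s).$$

If $W$ is the interpolant on $[a,b]$, then $W(z)-w(z)=E(T,0)$. A ratio of positive affine functions is monotone, so a step changes the interpolant by $\max_{k<H}|E(T_k,0)|$ in sup norm. Also, $|E(T,0)-E(T,\kappa)|\le|\kappa|$.

### 3.3. The inequality along a tower

**Lemma 2.** *Consider a step in block $n$, and let $|\kappa|$ be bounded by a fixed power of $n$. Let $V$ and $V'$ be the values before and after the step. Then*
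$$V'-V\ge B(T_H,\kappa)-B(T_0,\kappa)+C^{-1}\max_{k\le H}|E(T_k,\kappa)-E(T_0,\kappa)|^2-C\lambda^n.$$

*Proof.* In this proof a subscript $k$ refers to $T_k$. Let $I_k$ be the arc spanned by $T_k$, and put
$$M_k=\gamma|I_k|,\quad\tilde M_k=\gamma|hI_k|,\quad\dot m_k=\tilde M_k-M_k,\quad\dot r_k=\tilde p_k\tilde M_k-p_kM_k,\quad\xi_k=\log\frac{p_k}{1-p_k}.$$
The numbers $m_k$ and $r_k$ are $O(a_{n+1})$.

If $I_k$ has no interior break, Taylor's formula gives
$$\xi_{k+1}-\xi_k=\tfrac12\int_{I_k}Nf+O(|I_k|^{1+\beta}).$$
At most $d$ of the atoms $I_k$, $k<H$, have interior breaks. **These breaks are positive**, because $x_0$ is a node. On such an atom $\log Df$ is nondecreasing up to $O(|I_k|)$, so $\xi_{k+1}-\xi_k\ge-C|I_k|$.

By (2.2) and (3.1), there are therefore numbers $K_i\ge0$, at most $d$ of them nonzero, such that
$$(\xi_k,m_k,r_k)=(\xi_0,m_0,r_0)+\sum_{i<k}\big(\tfrac12M_i+K_i,\ \dot m_i,\ \dot r_i\big)+O(\lambda^n).\tag{3.7}$$

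Let $\Phi(\xi,m,r)$ have first and second derivatives polynomially bounded in $n$ on the relevant range. Then
$$\Phi_k-\Phi_0=\sum_{i<k}\Big(\tfrac12M\,\partial_\xi\Phi+\dot m\,\partial_m\Phi+\dot r\,\partial_r\Phi\Big)_i+\sum_{i<k}\mathcal J_i\Phi+O(\lambda^n),\tag{3.8}$$
where $\mathcal J_i\Phi=\Phi(\xi_i+K_i,m_i,r_i)-\Phi(\xi_i,m_i,r_i)$. To see this, replace the three sequences by the partial sums in (3.7), apply Taylor's formula, and replace them back. The errors are $O(\lambda^n)$ because $\sum(M_i+\tilde M_i)\le2\gamma$ and $\max(M_i+\tilde M_i)=O(\lambda^n)$.

Rule (3.8) applies to $\Lambda$ and $\Psi$, since $\Lambda=\log(1+e^{\xi+s})-\log(1+e^\xi)$. We have $\partial_\xi\Lambda=p^*-p$ and $\partial_\xi\Psi=\Lambda-sp$.

Expanding the definition of $V$ gives the exact identity
$$V'-V=\sum_{k<H}\Big(\tilde M\,\mathrm{KL}(\tilde p|p)+M\,\mathrm{KL}(p|\tilde p)-\tfrac12(m\dot r-r\dot m)\Big)_k.$$
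Applying (3.8) to $(m/2-\kappa)r$, we obtain
$$V'-V=\big[(m/2-\kappa)r\big]_0^H+\Sigma+\tilde\Sigma+O(\lambda^n),\tag{3.9}$$
where
$$\Sigma=\sum_{k<H}\big(\tilde M\,\mathrm{KL}(\tilde p|p)-s\dot r\big)_k,\qquad\tilde\Sigma=\sum_{k<H}\big(M\,\mathrm{KL}(p|\tilde p)-s\dot r\big)_k.$$

By (3.5), the summand of $\Sigma$ equals $\tilde M\,\mathrm{KL}(\tilde p|p^*)-(\Lambda\tilde M-spM)$. The last bracket is exactly the first summand in (3.8) for $\Phi=2\Psi$. Thus
$$\Sigma=-2\big[\Psi(p,s)\big]_0^H+\mathcal D+O(\lambda^n),\qquad\mathcal D=\sum_{k<H}\big(\tilde M_k\mathrm{KL}(\tilde p_k|p_k^*)+2\mathcal J_k\Psi\big).$$
Every term of $\mathcal D$ is nonnegative, by (3.6).

Exchanging $f$ with $g$, and $(w,\kappa)$ with $(-w,-\kappa)$, gives in the same way
$$\tilde\Sigma\ge-2\big[\Psi(\tilde p,-s)\big]_0^H-C\lambda^n.$$

Finally, (3.8) for $\Phi=E$ reads
$$E_k-E_0=\sum_{i<k}\big((\tilde p_i-p_i^*)\tilde M_i-2\mathcal J_i\Lambda\big)+O(\lambda^n).$$
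Cauchy–Schwarz, Pinsker's inequality and (3.6) give $|E_k-E_0|^2\le C\mathcal D+C\lambda^n$. Substituting in (3.9) proves the lemma. ∎

### 3.4. The Lyapunov function

We now choose $\kappa$ at each step so that the boundary terms in Lemma 2 telescope, up to nonnegative terms.

Number the steps by $j$. Let $(u,v)$, $Z_j$ and $V_j$ refer to the state before step $j$, and put $y_j=w_v$. Define
$$\kappa_{j-1}=\begin{cases}\kappa_j-y_j&\text{if step $j$ is }+,\\ y_{j+1}-2y_j&\text{if step $j$ is }-.\end{cases}$$
There are infinitely many $-$ steps, so this determines every $\kappa_j$. In block $n$ we have $|\kappa_j|\le C\bar a_n$, where $\bar a_n=\max_{|k-n|\le3}a_k$. Set
$$L_j=V_j-B(Z_j,\kappa_{j-1})+\Big(\tfrac12w_uw_v+\kappa_{j-1}w_v+\tfrac12w_v^2\Big).\tag{3.10}$$
With $T_0,\dots,T_H$ the triples of step $j$, put
$$\omega_j=\begin{cases}|y_j|+\max_k|E(T_k,\kappa_j)-E(Z_j,\kappa_{j-1})|&\text{if step $j$ is }+,\\ |y_{j+1}-y_j|+\max_k|E(T_k,\kappa_j)+y_{j+1}|&\text{if step $j$ is }-.\end{cases}$$

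**Lemma 3.** *In block $n$, we have $L_{j+1}-L_j\ge C^{-1}\omega_j^2-C\lambda^n$.*

*Proof.* Write $\kappa=\kappa_{j-1}$, $\kappa'=\kappa_j$, $y=y_j$ and $y'=y_{j+1}$. Apply Lemma 2 with $\kappa'$. Since $T_H=Z_{j+1}$, it remains to bound from below
$$R=B(Z_j,\kappa)-B(T_0,\kappa')+\text{(the increment of the bracket in (3.10))}.$$

*A $+$ step.* The pairs $(Z_j,\kappa)$ and $(T_0,\kappa')$ have the same $s$ and the same $r=w_u-w_{u+v}$. Passing from $Z_j$ to $T_0$ moves the left endpoint to the right, so $p$ and $\tilde p$ increase. By (3.6),
$$B(Z_j,\kappa)-B(T_0,\kappa')\ge\tfrac12ry+\tfrac14\big(E(T_0,\kappa')-E(Z_j,\kappa)\big)^2.$$
The bracket increases by $-\tfrac12ry+y^2$. Hence
$$R\ge y^2+\tfrac14\big(E(T_0,\kappa')-E(Z_j,\kappa)\big)^2.$$

*A $-$ step.* Put $x=w_u$. Then $(m,r)=(x-y,\,x-y')$ for $Z_j$, and $(m,r)=(-y,-y')$ for $T_0$. Use $\Psi\le s^2/2$ for $Z_j$, and (3.6) with lower value $p=0$ for $T_0$:
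$$B(Z_j,\kappa)\ge\big(\tfrac12(x-y)-\kappa\big)(x-y')-\tfrac12(x-y-\kappa)^2,$$
$$-B(T_0,\kappa')\ge-(\tfrac12y+\kappa')y'+\tfrac14\big(E(T_0,\kappa')+y'\big)^2.$$
The bracket increases by $\tfrac12x(y'-y)+\kappa'y'-\kappa y+\tfrac12(y'^2-y^2)$. In the sum of the polynomial terms, $x$ and $\kappa'$ cancel. Since $\kappa=y'-2y$, what remains is
$$\kappa(y'-2y)-\tfrac12\kappa^2+\tfrac12y'^2-y^2=(y'-y)^2.$$
Hence
$$R\ge(y'-y)^2+\tfrac14\big(E(T_0,\kappa')+y'\big)^2.$$

In both cases, adding the square term from Lemma 2 gives the claim. ∎

Put
$$\Delta_n=\sum_{j\in\text{block }n}\omega_j^2,\qquad e_n=\|U_n\|+\max_{j\in\text{block }n}|\kappa_j|.$$

**Lemma 4.** *We have $e_n^2\le C\bar a_n^3\sum_{|k-n|\le2}\Delta_k$.*

*Proof.* Let $\Omega$ be the sum of the $\omega_j$ over blocks $n-2,\dots,n+2$. Then $\Omega^2\le5\bar a_n\sum_{|k-n|\le2}\Delta_k$.

At a $+$ step, $y$ does not change and $|y|\le\omega_j$. At a $-$ step, it changes by at most $\omega_j$. So $|y|\le\Omega$ throughout these blocks.

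Let $j$ be in block $n$. Following the recursion for $\kappa$ forward to the next $-$ step gives $|\kappa_j|\le4\Omega$. Following $E$ back to the most recent $-$ step gives $|E(T_k,\kappa_j)|\le2\Omega$. So each step of block $n$ changes the interpolant by at most $6\Omega$, and $e_n\le(6a_{n+1}+4)\Omega$. ∎

### 3.5. The size of the Lyapunov function

Let $\mathcal L_n$ be the value of $L$ at the state $\mathcal P_n$. Recall the set $G$ from (D).

**Lemma 5.** *For a suitable $\lambda<1$, put $\varepsilon_n=\lambda^n+\sum_{k\le n}\lambda^{n-k}e_k$. Then for $n\in G$,*
$$|\mathcal L_n|\le C\min(1,\varepsilon_n),\qquad\mathcal L_n\ge-C\varepsilon_n^2.$$

*Proof.* The four numbers $w_u,w_v,w_{u+v},\kappa_{j-1}$ entering (3.10) are bounded for $n\in G$. They are also $O(\varepsilon_n)$, by (3.3) and the definition of $e_n$. The difference $|\mathcal L_n-V|$ is at most $C$ times the sum of their squares. So it suffices to prove the bounds for $V$.

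If an atom $I$ has no interior break, then
$$\log\frac{|fI|}{|I|}-\tfrac12\big(\log Df(a+)+\log Df(b-)\big)=O(|I|^{1+\beta}),\qquad I=[a,b],$$
and likewise for $g$. Therefore $\eta(fI)-\eta(I)=O(|I|^{1+\beta}+|hI|^{1+\beta})$. For the other atoms this difference is $O(1)$.

Cut the two towers of $\mathcal P_n$ after each atom that has an interior break. This produces at most $d+2$ subtowers $Q$, and on each of them $\eta$ is constant up to $O(\lambda^n)$. Since $a_{n+1}$ is bounded for $n\in G$, the two base atoms have comparable lengths by (F1), for both maps. So $\eta$ has bounded oscillation over all of $\mathcal P_n$.

Let $\nu_n$ be the probability measure proportional to $e^{W_n}dx$. On an atom,
$$\int_a^be^{W_n}dx=(b-a)\,e^{(w(a)+w(b))/2}.$$
Thus $\eta(I)$ differs from $\log(|hI|/\nu_n(I))$ by a constant, which does not affect $V$. This logarithm is bounded, because it has bounded oscillation and compares two probability vectors. Writing $X=|Q|$, $Y=|hQ|$ and $N=\nu_n(Q)$, we get
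$$V=\gamma\sum_Q(Y-X)\log(Y/N)+O(\lambda^n),\qquad|\log(Y/N)|\le C.\tag{3.11}$$

The image of the top atom of $Q$ is either an atom or an arc with endpoints among $x_u,x_v,x_{u+v}$. So (3.1) and (3.3) give $|Y-X|\le C\varepsilon_n$. This proves the first bound.

For the second bound, we claim that
$$|\sqrt N-\sqrt X|\le C\varepsilon_n.\tag{3.12}$$
For $k<n$ and $t\in[0,1]$, let $\nu$ be the probability measure proportional to $e^{W_k+tU_k}dx$. Then
$$\frac d{dt}\nu(Q)=\int(1_Q-|Q|)\Big(U_k-\int U_k\,d\nu\Big)d\nu.$$
This is at most $2\|U_k\|\nu(Q)$ in absolute value.

It is also at most $C\lambda^{n-k}\|U_k\|$. This follows from (2.1) and (3.2), because on each $J\in\mathcal P_{k+1}$ the density of $\nu$ has supremum and variation at most $C\nu(J)/|J|$.

The geometric mean of the two bounds gives
$$\Big|\frac d{dt}\sqrt{\nu(Q)}\Big|\le C\lambda^{(n-k)/2}\|U_k\|.$$
The passage from Lebesgue measure to $\nu_{n_0}$ contributes $O(\lambda^{n/2})$ in the same way. Summing over $k$ and increasing $\lambda$ proves (3.12).

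A term of (3.11) is negative only if $Y$ lies between $X$ and $N$. In that case $\sqrt Y$ is within $C\varepsilon_n$ of both $\sqrt X$ and $\sqrt N$.

- If $X\le4Y$, then $|Y-X|\le C\varepsilon_n\sqrt Y$ and $|\log(Y/N)|\le C\varepsilon_n/\sqrt Y$.
- If $X>4Y$, then $|Y-X|\le4(\sqrt X-\sqrt Y)^2\le C\varepsilon_n^2$.

So every term is at least $-C\varepsilon_n^2$. After one more increase of $\lambda$ in $\varepsilon_n$, so is the error term in (3.11). ∎

### 3.6. Proof of (3.4)

Lemma 3 gives
$$\mathcal L_{n+1}-\mathcal L_n\ge C^{-1}\Delta_n-C\lambda^n.\tag{3.13}$$
Since $\mathcal L_n$ is bounded on $G$, we have $\sum\Delta_n<\infty$.

For $n\in G$ and $k\le n$ we have $\bar a_k\le C(1+n-k)^2$. By Lemma 4 and Cauchy–Schwarz, there is $\lambda_1\in(\lambda,1)$ such that
$$\varepsilon_n^2\le CR_{n+2}\quad(n\in G),\qquad\text{where }R_n=\lambda_1^n+\sum_{k\le n}\lambda_1^{n-k}\Delta_k.$$
Since $R_n\to0$, Lemma 5 shows that $\mathcal L_n\to0$ along $G$. Summing (3.13) and using the lower bound in Lemma 5 gives
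$$\sum_{k\ge n}\Delta_k\le CR_{n+2}\qquad(n\in G).$$

The sequence $A_n=R_n+\sum_{k>n}\Delta_k$ satisfies $A_{n+1}=A_n-(1-\lambda_1)R_n$. So it decreases. For $n\in G+2$ we have $A_n\le CR_n$, so at those times it decreases by a fixed factor.

Since $G$ has positive lower density, $A_n$ decays exponentially, and so does $\Delta_n$. Lemma 4 now gives (3.4). This proves Theorem A. ∎

## 4. Proof of Theorem B

By reflection, assume $c>0$. At least two of the $c_i$ are then positive. The notation of Section 3 is no longer in force.

### 4.1. A family of maps

Fix $\alpha$. For $b=(b_2,\dots,b_d)\in\mathbb R^{d-1}$ and $b_1=0$, let $f_b$ be the lift with rotation number $\alpha$ and
$$Df_b(x)=\mathrm{const}\cdot\exp\Big(-\sum_ic_i\{x-b_i\}\Big).$$
The constant is determined by $\int_0^1Df_b=1$. The value $f_b(0)$ is unique and continuous in $b$, because the rotation number is continuous and is strictly increasing at irrational values [KH, §11.1].

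The map $f_b$ is piecewise analytic. It has $Nf_b=-c$ and $\operatorname{Var}\log Df_b\le2\sum|c_i|$. When the $b_i$ are distinct mod $1$, its breaks have sizes $c_i$.

Let $\pi_b$ be the conjugacy to the translation by $\alpha$, normalized by $\pi_b(0)=0$. It depends continuously on $b$, by unique ergodicity. The map
$$\Theta(b)=(\pi_b(b_2),\dots,\pi_b(b_d))$$
is continuous and at bounded distance from the identity. We must find many points in $\Theta^{-1}(\theta)$.

We will distinguish them by the probability measures $\nu_{b,n}$ on $\mathbb T$, where $\nu_{b,n}$ is the image of Lebesgue measure under $x\mapsto q_n\pi_b(x)\bmod1$. Call $b$ *$n$-collided* if each $\Theta_i(b)$ equals $j_i\alpha$ mod $1$ for some $0\le j_i<q_n$.

### 4.2. Limits at large partial quotients

Let $P=(P_1,\dots,P_d)$ be a configuration of points of $\mathbb T$, and let $\nu$ be a probability measure. Write $\boldsymbol\delta_z$ for the unit mass at $z$. Let $\sigma$ be the function of zero mean on $\mathbb T$ with
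$$d\sigma=\sum_ic_i\boldsymbol\delta_{P_i}-c\nu,$$
and let $U$ be its primitive with $U(0)=0$. A *gap* is a component of $\mathbb T\setminus\{P_1,\dots,P_d\}$. Call $(P,\nu)$ *admissible* if:

**(a)** $\nu$ is supported on the set where $U$ is maximal;

**(b)** $|\sigma|$ is almost everywhere constant on each gap.

The function $\sigma$ is nonincreasing on each gap. So for an admissible pair, a gap carries either no mass or a single atom. In the second case $\sigma$ changes sign at the atom, whose mass is $2|\sigma|/c$.

Admissibility is invariant under rotations of $\mathbb T$. We identify configurations having $P_1=0$ with points of $\mathbb T^{d-1}$.

**Lemma 6.** *Take a sequence of triples $(\alpha,b,n)$ with $n$ even, $n\to\infty$ and $a_{n+1}\to\infty$. Suppose that $q_n\Theta(b)\to P$ mod $1$ and that $\nu_{b,n}\to\nu$ weakly. Then $(P,\nu)$ is admissible. If every $b$ is $n$-collided, then $P=0$ and $\nu=\boldsymbol\delta_{1/2}$.*

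*Proof.* Write $f=f_b$, $q=q_n$ and $p=p_n$. Put $\delta=q\alpha-p>0$ and $\tau=q\delta<1/a_{n+1}$. In the coordinate $t=q\pi_b(x)$, the map $F=f^q-p$ is the translation by $\tau$. Consider the following functions of $t$:
$$\hat\sigma=\log DF(x),\qquad S=\sum_{j<q}Df^j(x),\qquad\ell=F(x)-x>0.$$
Let $\hat\nu$ be the measure $S\,dx$, written in the coordinate $t$. The constants in (F1) and (F2) are uniform along the sequence.

*Convergence.* The breaks of $F$ are at $t=q\Theta_i-jp-j\delta+ql$, for $0\le j<q$ and $l\in\mathbb Z$, where $\Theta_1=0$. The map $(j,l)\mapsto ql-jp$ is a bijection onto $\mathbb Z$. So $d\hat\sigma$ is the sum of $-c\hat\nu$ and, for each $i$, one atom of size $c_i$ within $\tau$ of each point of $q\Theta_i+\mathbb Z$.

With $\psi=\log Df\circ\pi_b^{-1}$, we have $\hat\sigma(t)=\sum_{j<q}\psi(t/q+j\alpha)$. Replacing $\alpha$ by $p/q$ shifts each term by less than $\tau$ in $t$. This changes the sum by at most $C\tau\operatorname{Var}\psi$ in $L^1$ on each unit interval. The new sum is $1$-periodic and has zero mean by (F1). It is exactly the function $\sigma$ of the pair $(q\Theta(b),\nu_{b,n})$.

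Hence $\hat\sigma\to\sigma$ in $L^1_{\rm loc}$, and $\hat\nu$ converges to the periodic lift of $\nu$. By monotonicity, $\hat\sigma(t)\to\sigma(t)$ at every point $t$ of a gap that is not an atom of $\nu$.

On a bounded $t$-interval the values of $S$ are mutually comparable, by (F2). Therefore
$$S(t)\ell(t)\asymp\hat\nu([t,t+\tau]).\tag{4.1}$$

*Property (a).* The ratio $\ell(t+\tau)/\ell(t)$ is the mean of $DF$ on $[x,Fx]$. The function $\hat\sigma$ has locally uniformly bounded variation, and by (F1) the values of $\ell$ at points less than $\tau$ apart are comparable. It follows that
$$\tau\log\big(\ell(t)/\ell(0)\big)\to U(t)$$
locally uniformly. If $U(t_1)<\max U$, then (4.1) gives $\hat\nu([t,t+\tau])\le Ce^{-\mathrm{const}/\tau}$ for $t$ near $t_1$. Summing over $O(1/\tau)$ intervals shows that $\nu$ vanishes near $t_1$.

*Property (b).* Let $j<q$ and $1\le i\le n-2$. One of $j\pm q_i$ lies in $[0,q)$, and by (F1) the corresponding term of $S$ is comparable to $Df^j$. So $\max_jDf^j\le CS/n$.

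On an interval containing no break of $F$, differentiation in $x$ gives
$$\hat\sigma'=-cS,\qquad\ell'=e^{\hat\sigma}-1,\qquad S'=-\frac c2\Big(S^2-\sum_{j<q}(Df^j)^2\Big)=-\frac c2S^2(1+o(1)).$$
Use the bounded quantity $\hat\sigma$ as the variable. Integrating once gives $S=S_*e^{\hat\sigma/2}(1+o(1))$. Integrating again gives
$$\tfrac c4S_*\ell=K-\cosh(\hat\sigma/2)+o(1).\tag{4.2}$$
Here $S_*>0$ and $K$ are constant on the interval, and the errors are uniform.

By (4.1), the left side of (4.2) tends to $0$ at every non-atom of $\nu$ in a given gap. So $\cosh(\sigma/2)=\lim K$ at all these points. This proves (b).

*The collided case.* Here $q\Theta_i\equiv j_i\delta$ mod $1$, so $P=0$. The map $F$ has a break of size exactly $c$ at $t=0$, and no other break in $|t|<1-\tau$. Thus $|\hat\sigma(0+)|\ge c/2$ or $|\hat\sigma(0-)|\ge c/2$.

Since $\ell>0$, equation (4.2) gives $K\ge\cosh(c/4)-o(1)$ on the corresponding side. So $|\sigma|\ge c/2$ on the unique gap. A nonincreasing function on $(0,1)$ with constant nonzero modulus and zero mean changes sign at $1/2$. Hence $\nu=\boldsymbol\delta_{1/2}$. ∎

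### 4.3. Two branches over one configuration

Put $\rho(\nu,z)=\int\operatorname{dist}(t,z)\,d\nu(t)$.

**Lemma 7.** *There are $\varepsilon>0$ and two continuous paths $(P^\pm(s),z^\pm(s))$ in $\mathbb T^{d-1}\times\mathbb T$, $0\le s\le1$, such that*
$$P^+(1)=P^-(1)=:P^*,\qquad\operatorname{dist}(z^+(1),z^-(1))\ge3\varepsilon.$$
*Each path $(P(s),z(s))$ has the following two properties.*

1. *If $(P(s),\nu)$ is admissible and $\rho(\nu,z(s))\le\varepsilon$, then $\nu=\boldsymbol\delta_{z(s)}$.*
2. *Either $(P(0),z(0))=(0,1/2)$, or every admissible pair $(P(0),\nu)$ has $\nu=\boldsymbol\delta_{z(0)}$.*

*Proof.* We describe the paths up to rotation; at the end they are normalized so that $P_1=0$. Let $\sigma^0$ and $U^0$ be the functions of the pair $(P,\boldsymbol\delta_z)$. For any $\nu$, we have $\|\sigma-\sigma^0\|_{L^1}\le C\rho(\nu,z)$.

Call $(P,z)$ *free* if $z$ lies in a gap, $z$ is the unique maximum point of $U^0$, and $\sigma^0(z\mp)=\pm c/2$.

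Property 1 holds, for small $\varepsilon$, along any compact path of free pairs. Indeed, (a) forces $\nu$ to be supported in the gap containing $z$. Then (b) gives $\nu=\boldsymbol\delta_{z'}$ and $|\sigma|=c/2$ on that gap. The difference $\sigma-\sigma^0$ equals $c$ or $-c$ between $z$ and $z'$, and vanishes elsewhere. Its mean is zero, so $z'=z$.

**Case I: some $c_i$ lies in $(0,c)$.** Put $c'=c_i$ and $c''=c-c'$. For $|r|\le1/2$, place break $i$ at $-c''r/c$ and all the other breaks at $c'r/c$. Take $z=1/2$.

The weighted mean of the positions is $0$. So $U^0$ is convex on $(-1/2,1/2)$, with slope $-c/2$ at the left end and $c/2$ at the right end. The pair is therefore free.

The two paths run from $r=0$ to $r=\pm1/2$. Measured from break $i$, both end with the other breaks at $1/2$. They end with $z$ at the two distinct points $1/2\pm c''/(2c)$.

**Case II: every positive $c_i$ is at least $c$.** Split the positive breaks into two nonempty groups, with sums $c',c''\ge c$. The negative breaks have sum $c-c'-c''<0$; place them at $0$. For $0\le r\le1$, place the two positive groups at $-x'$ and $x''$, where
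$$x'=\frac{rc''}{c'+c''},\qquad x''=\frac{rc'}{c'+c''}.$$

For $z=0$, the function $\sigma^0$ equals $c'$ on $(-x',0)$, equals $-c''$ on $(0,x'')$, and vanishes elsewhere. So $U^0$ is a tent with its peak at $0$.

For $z=1/2$, the function $U^0$ is this tent plus $c|t|/2$ on $[-1/2,1/2]$. Hence $(P,1/2)$ is free for $0\le r\le r_0$, if $r_0>0$ is small.

The first path has $z=1/2$ and runs from $r=0$ to $r=r_0$. The second has $z=0$ and runs from $r=1$ to $r=r_0$. It remains to check both properties for the second path.

For property 1, if $\varepsilon$ is small, then (a) confines $\nu$ to $(-x',x'')$. By (b) and closeness to $\sigma^0$, we have $|\sigma|>c/2$ on both gaps adjacent to $0$. An atom in either gap would have mass greater than $1$. So $\nu=\boldsymbol\delta_0$.

For property 2, let $r=1$, so that $-x'\equiv x''$, and let $(P,\nu)$ be admissible. The function $U$ is concave on $(-x',x'')$, has a corner at $0$, and takes equal values at the two ends. By (a), $\nu$ has no mass at this common endpoint. Hence
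$$\sigma(-x'+)-\sigma(x''-)=c'+c''.$$
Suppose $\nu$ has an atom in $(-x',0)$. Then $\sigma\le c/2<c'$ on that gap. On $(0,x'')$, the function $\sigma$ is negative, hence constant by (b), and it is less than $-c''$ by the last display. This gives $\int\sigma<c'x'-c''x''=0$, a contradiction. The other gap is symmetric, so $\nu=\boldsymbol\delta_0$. ∎

Lemmas 6 and 7 yield constants $A$, $n_1$ and $\eta>1/A$, depending only on the sizes, with the following property. Let $n\ge n_1$ be even, let $a_{n+1}\ge A$, and suppose that $\operatorname{dist}(q_n\Theta(b),P(s))<\eta$ for one of the two paths. Then:

**(I)** $\rho(\nu_{b,n},z(s))\ne\varepsilon$.

**(II)** If $s=0$, and $b$ is $n$-collided in case $P(0)=0$, then $\rho(\nu_{b,n},z(0))<\varepsilon$.

Indeed, a sequence of counterexamples with $A,n_1\to\infty$ and $\eta=2/A$ would have a subsequential limit contradicting Lemma 6 or Lemma 7. Distances in $\mathbb T^{d-1}$ are taken in the sup norm.

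### 4.4. The degree argument

Assume that $0,\theta_2,\dots,\theta_d$ are distinct and that the set
$$\mathcal N=\{n\text{ even}:\ a_{n+1}\ge A,\ \operatorname{dist}(q_n\theta,P^*)<\eta\}$$
is infinite. This covers both cases of Theorem B:

- For almost every $\alpha$, infinitely many even $n$ have $a_{n+1}\ge A$. By Weyl's metric theorem, the corresponding points $q_n\theta$ are equidistributed for almost every $\theta$.
- Take $\alpha=[0;A,A,\dots]$ with $A$ an integer, and a rational $\theta$ within $\eta$ of $P^*$. The sequence $q_n$ is purely periodic modulo any integer, and $q_0=1$. So $q_n\theta=\theta$ for infinitely many even $n$.

Lift $\theta$ to $\mathbb R^{d-1}$. Call a bounded open set $\Omega\subset\mathbb R^{d-1}$ *essential* if $\theta\notin\Theta(\partial\Omega)$ and $\deg(\Theta,\Omega,\theta)=1$. A large ball is essential.

**Lemma 8.** *If $\Omega$ is essential, then for all large $n\in\mathcal N$ both sets*
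$$\Omega^\pm=\{b\in\Omega:\ \rho(\nu_{b,n},z^\pm(1))<\varepsilon\}$$
*are essential.*

*Proof.* Fix one of the two paths. Lift $P(s)$ to a path $\hat P(s)$ in $\mathbb R^{d-1}$ with $|\hat P(1)-q_n\theta|<\eta$. Put
$$\theta(s)=\big(\hat P(s)+\zeta(s)\big)/q_n,$$
where $\zeta$ is affine in $s$ and $\zeta(1)=q_n\theta-\hat P(1)$.

If $P(0)\ne0$, take $\zeta(0)=0$. If $P(0)=0$, choose $0\le j_i<q_n$ with $j_ip_n\equiv\hat P_i(0)\pmod{q_n}$, and take $\zeta_i(0)=j_i\delta_n$. Then $\theta_i(0)\equiv j_i\alpha$ mod $1$, so every point of $\Theta^{-1}(\theta(0))$ is $n$-collided.

In both cases $|\zeta(s)|<\eta$ and $\theta(1)=\theta$. The path $\theta(s)$ has diameter $O(1/q_n)$, so it avoids $\Theta(\partial\Omega)$ for large $n$.

Let $\Omega_s=\{b\in\Omega:\rho(\nu_{b,n},z(s))<\varepsilon\}$. The function $\rho(\nu_{b,n},z(s))$ is continuous in $(b,s)$. By (I), the equation $\Theta(b)=\theta(s)$ has no solution on the boundary of $\bigcup_s\Omega_s\times\{s\}$ in $\mathbb R^{d-1}\times[0,1]$. By (II), all solutions in $\Omega$ at $s=0$ lie in $\Omega_0$. Homotopy invariance and excision give
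$$\deg(\Theta,\Omega_1,\theta)=\deg(\Theta,\Omega_0,\theta(0))=\deg(\Theta,\Omega,\theta(0))=1.\qquad∎$$

Apply Lemma 8 repeatedly. At stage $k$, use a single level $n(k)\in\mathcal N$, larger than the previous one, for all the sets constructed so far. An essential set meets $\Theta^{-1}(\theta)$ in a nonempty compact set. So for every sequence $\omega\in\{+,-\}^{\mathbb N}$ there is a point $b(\omega)\in\Theta^{-1}(\theta)$ with
$$\rho\big(\nu_{b(\omega),n(k)},\,z^{\omega_k}(1)\big)<\varepsilon\quad\text{for all }k.\tag{4.3}$$
All the maps $f_{b(\omega)}$ have sizes $c_1,\dots,c_d$ and combinatorics $(\alpha,\theta)$.

### 4.5. The conjugacies are singular

Let $\omega$ and $\omega'$ differ in infinitely many places. Let $m$ and $m'$ be the images of Lebesgue measure under $\pi_{b(\omega)}$ and $\pi_{b(\omega')}$. Both measures are quasi-invariant and ergodic for the rotation by $\alpha$. So they are either equivalent or mutually singular.

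Suppose they are equivalent. The functions $\chi_n(y)=\operatorname{dist}(q_ny,z^+(1))$ satisfy
$$\|\chi_n(\cdot+\alpha)-\chi_n\|\le\delta_n\to0.$$
Every weak-\* limit point of $(\chi_n)$ in $L^\infty(m)$ is therefore invariant, and hence constant. Since $dm'/dm\in L^1(m)$, it follows that
$$\int\chi_n\,dm-\int\chi_n\,dm'\to0.$$
But by (4.3), this difference has absolute value at least $\varepsilon$ at $n=n(k)$ whenever $\omega_k\ne\omega'_k$. This is a contradiction.

So $m\perp m'$, and the conjugacy $h=\pi_{b(\omega')}^{-1}\circ\pi_{b(\omega)}$ has $Dh=0$ almost everywhere. There are continuum many sequences that pairwise differ in infinitely many places. This proves Theorem B. ∎
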